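\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\eps{\varepsilon}
\newcommand\vrho{\varrho}
\newcommand\cN{\mathcal N}
\newcommand\cL{\mathcal L}
\newcommand\cT{\mathcal T}
\newcommand\cQ{\mathcal Q}
\newcommand\cY{\mathcal Y}
\newcommand\sD{\mathsf D}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{On localization at all energies for the two-dimensional\\ Schr\"odinger operator with hard Poisson obstacles}
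\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Laplacian in the plane with Dirichlet conditions on identical discs centered at the points of a Poisson process. For every density, we prove that the entire spectrum is pure point, with a basis of exponentially decaying eigenfunctions. Except at the critical density of continuum percolation, we also obtain dynamical localization in every bounded energy interval.

\medskip\noindent{\bf R\'esum\'e.}
On consid\`ere le laplacien du plan avec conditions de Dirichlet sur des disques identiques centr\'es aux points d'un processus de Poisson. Pour toute densit\'e, le spectre est purement ponctuel, avec une base de fonctions propres \`a d\'ecroissance exponentielle. En dehors de la densit\'e critique de percolation, il y a localisation dynamique dans tout intervalle born\'e.
\end{abstract}

\section{Results}

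Let $X$ be a Poisson process on $\R^2$ with density $\vrho>0$. The \emph{quantum Lorentz gas} is the random operator
\begin{equation}
H_X=-\Delta\quad\text{on }\mathrm L^2(\Omega_X),\qquad \Omega_X=\{x:\ \dist(x,X)>1\},
\end{equation}
with Dirichlet boundary condition. It is the Poisson Hamiltonian $-\Delta+\sum_{\zeta\in X}u(x-\zeta)$ whose single-site potential $u$ equals $+\infty$ on the unit disc and $0$ elsewhere. By scaling, the choice of radius is no restriction. The operator is ergodic and its spectrum is almost surely $[0,+\infty[$. There is a critical density $\vrho_c\in\,]0,\infty[$ such that $\Omega_X$ has an unbounded component exactly when $\vrho<\vrho_c$ \cite{MR,ATT}. This is the case of interest.

We extend functions on $\Omega_X$ by zero. We write $\Lambda_L(x)$ for the square of side $L$ centered at $x$, $\chi_B$ for the characteristic function of $B$, $\chi_x=\chi_{\Lambda_1(x)}$, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm.

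\begin{theorem}\label{main}
For every $\vrho>0$, almost surely $H_X$ has pure point spectrum, with an orthonormal basis of eigenfunctions $\phi$ satisfying
\begin{equation}
\|\chi_x\phi\|\le C_\phi\, e^{-m_\phi|x|}\quad\text{for all }x\in\R^2,\qquad m_\phi>0 .
\end{equation}
If $\vrho\ne\vrho_c$, then for all $E_0<\infty$ and $s\in\,]0,1[$ there is $C<\infty$ such that
\begin{equation}\label{dyn}
\E\sup_t\|\chi_x\, e^{-itH_X}\chi_{[0,E_0]}(H_X)\,\chi_y\|_2^2\le C e^{-|x-y|^s}\quad\text{for all }x,y\in\Z^2 .
\end{equation}
In particular $\E\sup_t\||x|^pe^{-itH_X}\chi_{[0,E_0]}(H_X)\chi_0\|_2^2<\infty$ for all $p>0$.
\end{theorem}

The main point is that the starting hypothesis of the multiscale analysis holds at every energy. For $\Lambda=\Lambda_L(x)$, let $H_\Lambda$ be the Dirichlet Laplacian on $\Omega_X\cap\Lambda_{L-\tau_x}(x)$, where the $\tau_x$ are independent and uniform in $[0,\frac12]$. This small randomization of the side is used only in the Wegner estimate.

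\begin{theorem}\label{init}
Let $\vrho<\vrho_c$, $E>0$ and $\theta>0$. There are scales $L_n\in6\mathbb N$, $L_n\to\infty$, such that
\begin{equation}\label{suit}
\P\big\{\|\chi_{\Lambda_{L_n}\setminus\Lambda_{L_n-3}}(H_{\Lambda_{L_n}}-E)^{-1}\chi_{\Lambda_{L_n/3}}\|\le L_n^{-\theta}\big\}\longrightarrow1 .
\end{equation}
\end{theorem}

The scaling theory \cite{AALR} predicts that in two dimensions any amount of disorder localizes all states. For Poisson Hamiltonians, localization at all energies has been known only in dimension one \cite{St}. In higher dimension, Germinet, Hislop and Klein \cite{GHK1,GHK2}, building on Bourgain and Kenig \cite{BK}, proved it for bounded $u\ge0$ at the bottom of the spectrum, and in a fixed interval at high density. The later results \cite{GK2,DS,LLZ} on singular disorder also concern spectral edges.

A recent preprint of OpenAI \cite{O} gives pure point spectrum at every disorder for the Anderson model on $\Z^2$ with uniformly distributed potential. It does not assert exponential decay of eigenfunctions or dynamical localization. Its method needs random coupling constants that have a density and multiply rank one operators. The Lorentz gas has no coupling constants at all, since only the positions are random, and moving a disc is neither monotone nor of finite rank.

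We owe to \cite{O} the use of absorbing ports, the monotonicity in Lemma~\ref{closing}(a), the idea of a hierarchy of rare resonant cells, and the plan of Sections~\ref{secD} and~\ref{secend}. No result of \cite{O} is assumed. The new ingredients are Propositions~\ref{res} and~\ref{screen}. The first uses that the obstacles are impenetrable, so bounded single-site potentials are not covered. We obtain no useful bound on the localization length.

The next section describes the argument, and the remaining sections give the proofs.

\section{The main ideas}

Suppose that, at the energy $E$, the operator contains terms $-w_b\,v_b\otimes v_b$ with independent Cauchy variables $w_b$. Replacing $w_b$ by $i$ turns such a term into an absorber, or \emph{open port}. The open ports have a symmetric unitary scattering matrix $S$, and the numbers $|S_{ab}|^2$ form an electrical network. Restoring $w_b$ lowers the mean energy of this network. So, if the conductivity of the network is finite, it converges as the open ports become sparse. Planar annuli have small capacity, and this forces the limit to vanish. A quadratic recursion then turns small conductivity into fast decay. To run this scheme for $H_X$ we solve two problems.

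\emph{Finding ports.} Finitely many discs can enclose a cavity that communicates with the outside through one narrow gap. If the first mode of the gap is attenuated by about $\eps$, then up to an error $\eps^K$ the outside sees the cavity only through a $K\times K$ matrix. By moving discs hidden in the cavity, we make this matrix run \emph{exactly} through whole lines of rank one direction. This produces a Cauchy variable whose error is an arbitrarily high power of its strength and of its probability.

\emph{Showing that the ports absorb.} The ports are sparse and of rank one, while the space of waves is locally infinite dimensional, so a wave might avoid them all. We add artificial absorbers, much sparser than the ports. Being independent of the medium, they cannot be avoided. We then show that any artificial absorber can be traded for a port that absorbs almost as much. Since ports are far more numerous, the artificial absorbers were doing almost nothing, and they can be removed.

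\section{Preliminaries}

Constants $c,C>0$ may depend on $E$ and $\vrho$. The pairing $\scal{f,g}=\int fg$ is bilinear, and $\|u\|_U$ is the norm in $\mathrm L^2(U)$. We define $\Omega_Y$ for every closed set $Y$ of centers.

\begin{lemma}\label{lip}
Let $U$ be open and $R_Y=(-\Delta_{U\cap\Omega_Y}+1)^{-1}$. Then $\|R_Y-R_{Y'}\|\le C\delta$, where $\delta$ is the Hausdorff distance between $Y$ and $Y'$.
\end{lemma}

\begin{proof}
We may assume $Y\subset Y'$. Let $0\le h\le1$. Comparison with the exterior of one disc gives $R_Yh\le C\dist(\cdot,\Omega_Y^c)$. By the maximum principle, $0\le R_Yh-R_{Y'}h\le C\delta$. Now apply Schur's test.
\end{proof}

\begin{lemma}\label{wegner}
For $0<E\le E_1$, $\delta>0$ and $L\ge2$ we have $\P\{\dist(E,\sigma(H_{\Lambda_L}))\le\delta\}\le C_{E_1}\delta L^4/E$.
\end{lemma}

\begin{proof}
We may assume $\delta\le cE/L^4$. The number of Dirichlet eigenvalues $\le E$ of $\Omega_X\cap\Lambda_l$ is at most $Cl^2$. Let $n(E,l)$ be its mean. For $t\ge1$ we have $t(\Omega_X\cap\Lambda_l)\subset\Omega_{tX}\cap\Lambda_{tl}$. The laws of $X$ and $tX$ in $\Lambda_{tl+2}$ differ by $C(t-1)l^2$ in total variation. With $t^2=(E+\delta)/(E-2\delta)$ we get
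\[
n(E+\delta,l)-n(E-2\delta,l)\le n(E-2\delta,tl)-n(E-2\delta,l)+C(t-1)l^4 .
\]
Integrate over $l\in[L-\frac12,L]$. The difference on the right contributes at most $C(t-1)L^3$.
\end{proof}

From now until the proof of Theorem~\ref{main} we fix $E>0$ and $\vrho<\vrho_c$. We use the following standard facts.

\smallskip\noindent
(F1) \emph{Propagation of smallness} \cite{LR,ARRV}. Let $(-\Delta+V)u=g$ in a connected open set $U$, with $V$ bounded. For a disc $U_0\subset U$, a set $U_1\Subset U$, and small $\delta>0$,
\[
\|u\|_{H^1(U_1)}\le\delta^{-C}(\|u\|_{U_0}+\|g\|_U)+\delta\|u\|_U .
\]
If $u$ vanishes on a smooth arc of $\partial U$, then $\|u\|_{U_0}$ may be replaced by the norm of $\partial_nu$ on that arc. The proof by Carleman estimates allows complex $V$.

\smallskip\noindent
(F2) \emph{Percolation.} For $\vrho<\vrho_c$, the annulus $\Lambda_{3r}\setminus\Lambda_{2r}$ contains a circuit in $\Omega_X$ with probability tending to $1$ as $r\to\infty$. For $\vrho>\vrho_c$ the same holds for $\Omega_X^c$ \cite{MR,ATT}.

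\smallskip\noindent
(F3) \emph{Peierls' argument} (with \cite{LSS}). Suppose the sites of $\Z^2$ are bad with small probability and finite range of dependence. Then an annulus of width $m$ with $M$ sites contains $cm$ disjoint nested circuits of good sites, outside an event of probability $Me^{-cm}$.

\smallskip\noindent
(F4) \emph{Absorption.} Let $\cL$ have imaginary part $-\mathcal W\le0$, so that $\|\mathcal W^{1/2}u\|^2\le\|\cL u\|\|u\|$. If $\|u\|\le M(\|\cL u\|+\|\mathcal W^{1/2}u\|)$, then $\|u\|\le(2M+M^2)\|\cL u\|$. If $G=\cL^{-1}$, then $\im G=G\mathcal WG^*$ and $\|\mathcal W^{1/2}G\mathcal W^{1/2}\|\le1$.

\smallskip
Let $B$ be a disc, and let the obstacle $\Omega_Y^c$ lie in the concentric disc $\frac12B$. Suppose that the Dirichlet resolvent $G_Y$ of $B\cap\Omega_Y$ exists at $E$. The Dirichlet-to-Neumann form on $H^{1/2}(\partial B)$ is $\cN_Y(f,f')=\int(\nabla u\cdot\nabla u'-Euu')$, where $u,u'$ are the solutions with data $f,f'$. Solving in a thin annulus along $\partial B$ and cutting off gives
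\begin{equation}\label{sandwich}
\cN_Y-\cN_{Y'}=-J^\top(G_Y-G_{Y'})J ,
\end{equation}
where the fixed operator $J$ has exponentially decaying singular values. If the obstacle grows with normal velocity $V_n$, Hadamard's formula \cite{He} reads
\begin{equation}\label{hadamard}
\dot\cN(f,f')=\int V_n\,\partial_nu\,\partial_nu',\qquad \scal{g,\dot Gg'}=-\int V_n\,(\partial_nGg)(\partial_nGg').
\end{equation}

\section{Resonators}

\begin{proposition}\label{res}
There are a disc $B$, the form $\cN_*$ of a fixed obstacle in $\frac12B$, and an exponent $C$ with the following property. Given $\delta_0>0$ and an integer $K\ge1$, for all small $\eps$ there is a random quadruple $(Y,\cN,v,w)$ such that:
\begin{enumerate}
\item[(i)] $Y$ has a fixed finite number of points, its discs lie in $\frac12B$, and its law has density at most $C_K|\log\eps|^3$.
\item[(ii)] $\cN$ is a real symmetric form and $v$ a real functional on $H^{1/2}(\partial B)$, with $\|\cN-\cN_*\|\le\delta_0$ and $\eps^C\le\|v\|\le\delta_0$. The variable $w$ is standard Cauchy and independent of $(\cN,v)$.
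\item[(iii)] Outside an event of probability $C_K\eps^{K/4}$,
\[
\|\cN_Y-(\cN-w\,v\otimes v)\|\le C_K\eps^{K/4}.
\]
\item[(iv)] For $f\in H^{1/2}(\partial B)$ and $z\in\C$, the pair $(f,\cN f-zv)$ is the Cauchy data of a solution of $-\Delta u=Eu$ in $B\setminus\frac12B$, whose $H^1$ norm is at most $C(\|f\|+|z|)$.
\end{enumerate}
\end{proposition}

\subsection{A narrow gap}

Consider the unit discs centered at $\pm i\cosh\alpha$, with $\alpha$ small. The conformal map $Z=\frac\pi\alpha\arctan(z/\sinh\alpha)$ sends the region between them into the strip $|\im Z|<\frac\pi2$. The \emph{neck} is the set $|\re Z|<T$, where $T=\frac{\pi^2}{2\alpha}-T_0$ and $T_0$ is a large constant. Its middle section is $\Sigma=\{\re Z=0\}$.

In the coordinates $t=T-\re Z$, $\vartheta=\im Z+\frac\pi2$, the equation $-\Delta u=Eu$ becomes $-\Delta u=mu$, with $m=E|dz/dZ|^2\le\frac1{10}$. As $\alpha\to0$ we have $\frac{\pi^2}{2\alpha}-Z\to\pi/z$. So the coordinates converge, and the half-neck $0<t<T$ becomes a cusp, with $T=\infty$.

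A \emph{wave} is a solution in $]0,T[\,\times\,]0,\pi[$ that vanishes for $\vartheta=0,\pi$. It is \emph{capped} if it also vanishes for $t=0$. We write $u=\sum_ju_j(t)\sin j\vartheta$.

\begin{lemma}\label{neck}
Let $K\ge0$ and $K+\frac14\le\mu\le K+\frac34$. Given $c\in\C^K$ and $g\in H^1$ vanishing for $\vartheta=0,\pi$, there is a unique capped wave with $u_j'(0)=c_j$ for $j\le K$ and $u_j(T)=g_j(T)$ for $j>K$. It satisfies
\[
\|e^{-\mu t}u\|_{H^1}\le C_K(|c|+e^{-\mu T}\|g\|_{H^1}).
\]
For $T=\infty$ the condition at $T$ is replaced by finiteness of the left side. The solutions with $g=0$ converge locally as $\alpha\to0$.
\end{lemma}

\begin{proof}
Solve $-u_j''+j^2u_j=F_j$ with zero Cauchy data at $0$ if $j\le K$, and with Dirichlet data at both ends if $j>K$. The kernels are bounded by $j^{-1}\sinh j(t-t')_+$ and $(2j)^{-1}e^{-j|t-t'|}$. With the weight $e^{-\mu t}$ their norms are at most $|\mu^2-j^2|^{-1}<3$. Lift the data by cutoffs at the two ends and sum the Neumann series in $m$. The series converges term by term as $\alpha\to0$.
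\end{proof}

Let $U_1$ be the solution for $K=1$, $c=1$, $g=0$. It is positive by the maximum principle. Given $K$, let $U_2,\dots,U_K$ be the solutions with $g=0$ and with $c$ equal to the second, \dots, $K$th unit vector. Then $U_1,\dots,U_K$ is a basis of the solutions with $g=0$. Let $\chi(t)$ increase from $0$ to $1$ in the \emph{mouth} $1<t<2$, and put $y_j=[-\Delta,\chi]U_j$, computed in the original coordinates.

Let $\widetilde U$ be the analogue of $U_1$ on the whole neck $0<t<2T$. It has the same limit as $U_1$ when $\alpha\to0$. Taking $\mu=\frac54$, we see that
\begin{equation}\label{growth}
\|\widetilde U\|_{H^1}\le Ce^{5T/2}.
\end{equation}

\subsection{Proof of Proposition~\ref{res}}

\emph{Step 1: the design.} We first allow continua of centers. The \emph{wall} has its centers on the boundary of $[0,2a]\times[-a,a]$, except between $\pm i\cosh\alpha$. The \emph{cavity} is the vacant region inside the wall, cut along $\Sigma$. We place two objects in it, far from each other and from the wall.

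The first object is a disc of radius $2$ whose boundary is displaced by a function $h$. If $h$ is smooth and small in $C^2$, it is a union of unit discs. The second has as centers a translate of
\[
\{|z|=r+1,\ \im z\ge0\}\cup\pm[\cosh\alpha',r+1].
\]
For $\alpha'=0$ it encloses a connected \emph{chamber}. The lowest eigenvalue of the chamber decreases continuously and strictly from $\infty$ to $0$ with $r$, so it equals $E$ for some $r=r_E$.

For $\alpha=\alpha'=0$ the rest of the cavity is a connected domain $\mathcal C$ with two cusps. Its eigenvalues decrease strictly with $a$, so we can choose $a$ such that $E$ is not one of them for $h=0$, $r=r_E$. In the same way we choose $B$ so that the region between $\partial B$ and the wall is nonresonant for $\alpha=0$. This defines $\cN_*$. None of these choices depends on $K$.

\emph{Step 2: deforming the disc.} Let $\alpha=\alpha'=0$ and $r=r_E$, and let $G$ be the resolvent of $\mathcal C$ at $E$. Let $y_1,\dots,y_K$ belong to the cusp of the wall, and let $y_0$ be the function $y_1$ of the other cusp. We claim that the map
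\[
h\mapsto\widehat M(h)=(\scal{y_i,Gy_j})_{0\le i,j\le K}
\]
into the real symmetric matrices is a submersion at some smooth $h$ that is arbitrarily small in $C^2$.

The map is analytic on a small ball in $C^1$. Its rank is maximal on an open set, which contains a smooth $h_0$ for which the boundary has a straight segment. For $\xi$ in this segment put $\nu(\xi)=(\partial_nGy_i(\xi))_i$. This function is analytic, and its values span $\R^{K+1}$. Indeed, a linear relation would, by unique continuation, make a nontrivial combination of the solutions $\chi U_i-Gy_i$ vanish in $\mathcal C$. This would give a nonzero capped wave of finite energy in a cusp, which is impossible since $m<1$.

Suppose the maximal rank is not full. By the constant rank theorem, $\Psi\circ\widehat M=0$ near $h_0$ for some smooth $\Psi$ whose gradient at $\widehat M(h_0)$ is a symmetric matrix $\Xi\ne0$. Differentiate along two deformations with disjoint supports in the segment, using \eqref{hadamard}. For $\xi\ne\xi'$ we get
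\[
2\,\partial_n\partial_{n'}G(\xi,\xi')\;\nu(\xi)^\top\Xi\,\nu(\xi')=-\Psi''\big(\nu\nu^\top(\xi),\nu\nu^\top(\xi')\big).
\]
The right side is analytic across the diagonal. Put $k=\sqrt E$ and $d=|\xi-\xi'|$. By reflection, $\partial_n\partial_{n'}G$ equals $-kY_1(kd)/(2d)$ plus an analytic function, with $Y_1$ the Bessel function. Thus $d^2\partial_n\partial_{n'}G$ equals $-\frac k\pi\,d\,J_1(kd)\log d$ plus an analytic function. The logarithm must cancel, so $\nu(\xi)^\top\Xi\nu(\xi')\equiv0$ and $\Xi=0$, a contradiction. Hence the rank is full at $h_0$, and by analyticity at small nonzero multiples of $h_0$.

Consequently we can arrange $\widehat M_{10}\ne0$ and find a smooth family $h(s)$, with $s$ in a closed box $\mathcal B$, such that
\begin{equation}\label{limitmap}
\big((\widehat M_{ij})_{i,j\ge1},\ (\widehat M_{i0}/\widehat M_{10})_{i\ge2}\big)=s .
\end{equation}

\emph{Step 3: a sharp resonance.} Let $r$ range over a short interval $[r_-,r_+]$ around $r_E$, and let $\alpha'>0$ be small. By Lemma~\ref{lip} the cavity has exactly one eigenvalue $E'$ near $E$. Its normalized eigenfunction $\phi$ is close to the positive ground state of the chamber. Put $p_j=\scal{y_j,\phi}$ for $1\le j\le K$, and let $G_{\rm cav}$ be the resolvent of the cavity at $E$. If $p_1\ne0$, then
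\begin{equation}\label{M}
M:=(\scal{y_i,G_{\rm cav}y_j})_{i,j\ge1}=N+w_0\,ee^\top,\qquad e=\frac p{p_1},\quad \frac1{w_0}=\frac{E'-E}{p_1^2},
\end{equation}
where $N$ comes from the reduced resolvent. As $\alpha'\to0$ we have $p\to0$, and $N$ tends to the corresponding matrix for $\mathcal C$.

To find $e$, work at the energy $E'$ in the neck of the chamber, which has length $2T'$. The Wronskian $\int(\phi\,\partial_t\widetilde U-\widetilde U\partial_t\phi)\,d\vartheta$, with $\widetilde U$ capped on the chamber side, does not depend on $t$. At the cap it is bounded below, by positivity. By \eqref{growth}, $\phi$ has norm at least $ce^{-5T'/2}$ in the opposite mouth.

Now let $u$ be the wave in the whole neck that is capped on the side of $\mathcal C$ and equals $\phi$ at the other end. Outside the chamber $\phi=\chi u-\widetilde G[-\Delta,\chi]u$, where $\widetilde G$ is the resolvent of the union of $\mathcal C$ and the neck. Lemma~\ref{neck} with $\mu=\frac74$ gives $[-\Delta,\chi]u=\kappa(y_0+o(1))+O(e^{-7T'/2})$ for some number $\kappa$, and $u=O(|\kappa|+e^{-7T'/2})$ in the mouth. The lower bound just obtained forces $|\kappa|\ge ce^{-5T'/2}$. Hence $p_j=-\kappa(\widehat M_{j0}+o(1))$, where $o(1)$ is small with $\alpha'$ and $r_+-r_-$. So $p_1\neq0$, and by \eqref{limitmap} the pair $(N,e)$ is uniformly close to $s$.

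Fix a large number $A_0$. Fix $\alpha'$ so small that, in addition, $1/w_0>A_0$ at $r_-$ and $1/w_0<-A_0$ at $r_+$. By Lemma~\ref{lip}, these properties survive three further changes:
\begin{itemize}
\item we allow all sufficiently small $\alpha>0$;
\item we replace the sets of centers by fine finite subsets, which contain $\pm i\cosh\alpha$ and depend on $(s,r)$ in a Lipschitz way;
\item we shift all points except $\pm i\cosh\alpha$ by arbitrary, still smaller, offsets.
\end{itemize}
The wall stays closed except at its neck, and does not depend on $(s,r)$. By the same lemma, the map $(s,r)\mapsto(N,e,1/w_0)$ is Lipschitz, uniformly in $\alpha$ and in the offsets. By the Poincar\'e--Miranda theorem its image contains $\frac34\mathcal B\times[-A_0,A_0]$. Source and target have the same dimension. Therefore the image of Lebesgue measure dominates $c_K$ times Lebesgue measure on this box.

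\emph{Step 4: the view from outside.} Let $O$ be the union of the inner half-neck and the vacant part of $B$ outside the cavity. For $u\in H^1(O)$ vanishing on the obstacles, let $Pu$ be the capped wave in the inner half-neck that equals $u$ on $\Sigma$. Put $Au=[-\Delta,\chi]Pu$. Let $\sum_ja_j(u)U_j$ be the combination whose derivative at the cap has the same first $K$ modes as that of $Pu$. Lemma~\ref{neck}, used with $0$ and with $K$, gives
\begin{equation}\label{A}
\|A\|+\|a\|\le C_Ke^{-T/2},\qquad\Big\|Au-\sum_ja_j(u)y_j\Big\|\le C_Ke^{-KT}\|u\|_{H^1}.
\end{equation}
The solution in the cavity with the same data on $\Sigma$ is $\chi Pu-G_{\rm cav}Au$. The same formula holds for the capped half-neck, with its resolvent $G_{\rm cap}$. So $\cN_Y$ is the Dirichlet-to-Neumann form of
\[
\int_O(\nabla u\cdot\nabla u'-Euu')+\scal{Au,(G_{\rm cap}-G_{\rm cav})Au'}.
\]
We have $\|G_{\rm cav}\|\le C_K(1+|w_0|)$. By \eqref{M} and \eqref{A}, up to an error $C_Ke^{-KT}(1+|w_0|)$ this form is $\mathfrak l_N-w_0\,v_0\otimes v_0$, where $v_0=e\cdot a$ and
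\[
\mathfrak l_N(u,u')=\int_O(\nabla u\cdot\nabla u'-Euu')+\scal{Au,G_{\rm cap}Au'}-a(u)^\top Na(u').
\]
The last two terms are small, so the Dirichlet problem for $\mathfrak l_N$ is uniformly solvable. Let $\cN$ be its Dirichlet-to-Neumann form. Let $\varphi$ solve $\mathfrak l_N\varphi=v_0$ with zero data on $\partial B$, and put $v=-\partial_n\varphi$ on $\partial B$ and $g=v_0(\varphi)$. By the rank one formula, the Dirichlet-to-Neumann form of $\mathfrak l_N-w_0v_0\otimes v_0$ is
\[
\cN-w\,v\otimes v,\qquad 1/w_0=1/w+g,
\]
and its Dirichlet problem has an inverse of norm at most $C(1+|w|)$. Property (iv) and the upper bounds in (ii) are clear, if the discretization is fine enough.

For the lower bound on $v$, test the equation of $\varphi$ with $\widetilde U$, capped on the inner side and cut off in the outer mouth. As $\alpha\to0$ we have $a(\widetilde U)\to(1,0,\dots,0)$, so $v_0(\widetilde U)\to1$. The two small terms of $\mathfrak l_N$ contribute $o(1)$, by \eqref{A} applied to $\varphi$. By \eqref{growth}, $\varphi$ has norm at least $ce^{-5T/2}$ in the outer mouth. Since $\|\varphi\|_{H^1}\le1$, (F1) gives $\|v\|\ge e^{-CT}$, with $C$ independent of $K$. In the mouth we apply (F1) after odd reflection in $\vartheta$.

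\emph{Step 5: the law.} Choose $T$ uniformly in $[|\log\eps|,|\log\eps|+1]$. Choose the offsets, and a small rigid motion of the whole configuration, uniformly. Take $(N,e)$ uniform in $\frac12\mathcal B$. These data determine $\cN$, $v$ and $g$. Take an independent standard Cauchy variable $w$ and define $w_0$ by $1/w_0=1/w+g$.

If $|w_0|<1/A_0$, rewrite $M=N+w_0ee^\top$ as $(N-\frac2{A_0}ee^\top)+(w_0+\frac2{A_0})ee^\top$. In all cases $M$ is now represented by a point of $\frac34\mathcal B\times[-A_0,A_0]$ whose law has bounded density. Choose $(s,r)$ from Lebesgue measure conditioned to be mapped to this point. By Step~3, the law of $(s,r)$ has bounded density.

The resulting configuration $Y$ has the matrix $M$. The gap of its wall ranges over an interval of length about $|\log\eps|^{-3}$, which gives (i). Step~4 gives (iii) on the event $|w|,|w_0|\le\eps^{-K/4}$. \qed

\section{Ports}

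Divide the plane into square \emph{cells} of a large fixed side. Each cell has a concentric disc $\sD$, with $2\sD$ at distance more than $2$ from the boundary of the cell, and three disjoint discs $B^1,B^2,B^3\Subset\frac12\sD$. A \emph{prepared cell} contains only the following independent objects.
\begin{itemize}
\item In $B^1$, a \emph{growing obstacle}. It has three centers $\sigma z_j$, relative to the center of $B^1$. The $z_j$ are uniform near the cube roots of unity, and $\sigma$ is uniform in a short interval around $\frac1{100}$. When $\sigma$ increases, the whole boundary moves outwards with speed at least $\frac14$.
\item In $B^2$, a \emph{test triple}: three independent centers, uniform near the center of $B^2$.
\item In $B^3$, a translate of $B$, either nothing or a resonator of \emph{level} $m\ge1$. This is the configuration of Proposition~\ref{res} with $\eps=\eps_m$.
\end{itemize}
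Here $\eps_{m+1}=\eps_m^{10C_0}$, with $C_0\ge1$ from Proposition~\ref{screen}; that exponent does not depend on this choice. We choose the radii so that $E$ is not a Dirichlet eigenvalue of any $B^j$, or of $\sD$, with the finitely many reference obstacles removed. We then take $\delta_0$ and the tolerances small.

If $\eps_1$ is small, then by Proposition~\ref{res}(i) the Poisson law in a cell is a mixture. It gives weight $c$ to prepared cells with empty $B^3$, weight $c\eps_m$ to those of level $m$, and the rest to some other law. We sample $X$ from this mixture, together with the variables $(\cN,v,w)$.

Fix $n$ and write $\eps=\eps_n$. At \emph{stage} $n$, cells of level less than $n$ no longer count as prepared. The \emph{skeleton} consists of the set of prepared cells and the configuration outside them. Given the skeleton, the contents of the prepared cells are independent, and each has level $n$ with probability at least $\eps/2$. A prepared cell $b$ with a resonator is a \emph{port}, located at its center $x_b$. Lengths are rounded so that squares are unions of cells, and cutoff functions vary only near cell boundaries unless we say otherwise.

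Given a box, remove from it the obstacles and the discs $B^j$ of the prepared cells. Cells within distance $1$ of its boundary count as unprepared. On the remaining domain, with Dirichlet conditions except on the circles $\partial B^j$, consider the form
\begin{equation}
\cL(u,u')=\int(\nabla u\cdot\nabla u'-Euu')+\sum\cN(u,u')-\sum_{\text{ports }b}t_b\,v_b(u)v_b(u').
\end{equation}
The middle sum runs over the removed discs. For a resonator, $\cN$ is the form of Proposition~\ref{res}, and otherwise it is the true form. A port is \emph{open} if $t_b=i$ and \emph{closed} if $t_b=w_b$. We call $\cL$ a \emph{system}, and we put $G=\cL^{-1}:(H^1)^*\to H^1$. If we replace $\cN-t_bv_b\otimes v_b$ by $\cN_Y$ at every port, $G$ becomes the compression of $(H_\Lambda-E)^{-1}$.

All boxes will have side at most $\eps^{-C}$. Constant factors may depend on $K$, but \emph{exponents denoted $C$ do not}. A random quantity is \emph{negligible} if, for every $N$ and all $K\ge K(N)$, it is at most $\eps^N$ outside an event of probability $O(\eps^N)$. It is \emph{tempered} if the same holds with the bound $\eps^{-C_N}$ in place of $\eps^N$. The product of a tempered and a negligible quantity is negligible. Only finitely many $N$ are used in the end, and $K$ is chosen last.

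\begin{lemma}\label{tempered}
For every system $\|G\|$ is tempered. Replacing closed ports by the true resonators changes $G$ by a negligible amount. For the system with all ports open in a box of side $r$, we have $\P\{\|G\|>r^C\}\le C/r$ if $K$ is large.
\end{lemma}

\begin{proof}
Start from Lemma~\ref{wegner}. Proposition~\ref{res}(iii) and a Neumann series give the bound when all ports are closed. A partly open system differs from this one by $\sum(w_b-i)v_b\otimes v_b$, summed over the open ports. So (F4) applies, with $M$ bounded by $C\max_b(1+|w_b|)$ times the previous bound. The second claim follows from the resolvent identity. For the third, use the thresholds $r^5$ for the true resolvent and $r^3$ for the $|w_b|$.
\end{proof}

Let $V$ have as columns the $v_b$ of the open ports. By (F4), the matrix
\[
S=1+2iV^\top GV
\]
is unitary, and it is symmetric. If the system with all ports open is invertible, so is almost surely every partly closed one, because the relevant determinant is a nonzero polynomial in the $w_b$. Otherwise we put $S=1$; the probability of this is $O(\eps^N)$.

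Close a set of open ports, and write $S$ in blocks $S_{11},S_{12},S_{21},S_{22}$, the index $2$ referring to that set. By the resolvent identity, the new scattering matrix is the value at $z=1$ of
\begin{equation}\label{Sz}
S(z)=S_{11}+zS_{12}(1-z\mathsf ZS_{22})^{-1}\mathsf ZS_{21},\qquad \mathsf Z=\operatorname{diag}\frac{w_b-i}{w_b+i}.
\end{equation}
This rational function is a contraction for $|z|\le1$ and unitary for $|z|=1$. The entries of $\mathsf Z$ are independent and uniform on the circle, so $S(z)$ has the law of $S(1)$ for $|z|=1$. For a real function $f$ on the open ports, with $F=\operatorname{diag}f$, put
\[
\cQ(f)=\tfrac12\sum_{a,b}|S_{ab}|^2(f_a-f_b)^2=\tr(F^2-FSFS^*).
\]
Part (a) of the next lemma is from \cite{O}. Part (b) is of the type found in \cite{AENSS,O}.

\begin{lemma}\label{closing}
Let $\E'$ be the average over the $w_b$ of the ports being closed.
\begin{enumerate}
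\item[(a)] If $f$ does not depend on these $w_b$, the energy $\cQ'$ after closing satisfies $\E'\cQ'(f)\le\cQ(f)$.
\item[(b)] If $D,D'$ are sets of ports that stay open, then
\[
\|S_{DD'}\|_2^{1/2}\le\E'\|S(1)_{DD'}\|_2^{1/2}\le\|S_{DD'}\|_2^{1/2}+C\|S_{D2}\|_2^{1/2}\|S_{2D'}\|_2^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) It suffices to close one port $b$, and we may assume $f_b=0$. Then $S(1)=S_{11}+\gamma uu^\top$, with $u=S_{12}$ and $\gamma=\mathsf Z/(1-\mathsf ZS_{bb})$. If $u\ne0$ then $\E'\gamma=0$. Moreover
\[
\cQ'(f)-\cQ(f)=-2\re(\gamma\,u^\top FS_{11}^*Fu)-|\gamma|^2(u^*Fu)^2 .
\]

(b) The first inequality is subharmonicity in $z$. For a contraction $B$, the operator $(1-zB)^{-1}$ has positive real part. Polarization and Kolmogorov's inequality give $\int_{|z|=1}|a^\top(1-zB)^{-1}a'|^{1/2}|dz|\le C(|a||a'|)^{1/2}$. Apply this with $B=\mathsf ZS_{22}$, $a=S_{2D}\xi$ and $a'=\mathsf ZS_{2D'}\xi'$, where $\xi,\xi'$ are independent standard Gaussian vectors. Then use that $\E|\xi^\top M\xi'|^{1/2}$ is comparable to $\|M\|_2^{1/2}$ for every matrix $M$.
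\end{proof}

\section{Screening}

\begin{proposition}\label{screen}
There is $C_0$, independent of $K$, such that the following holds with $\ell=\eps^{-C_0}$. For the system in $\Lambda_{10\ell}$ with all ports open, $\|\chi_{\Lambda_{2\ell}}G\chi_{\Lambda_{4\ell}^c}\|$ is negligible.
\end{proposition}

In this section all ports are open. Put $\lambda=|\log\eps|$ and $\eta_0=e^{-\lambda^2}$. For a function $W$ with $\eta_0\le W\le3$, let $G_W=(\cL-iW)^{-1}$. Its norm is at most $C/\eta_0$. By Proposition~\ref{res}(iv), solutions extend into the annuli $B^j\setminus\frac12B^j$. Their traces on the circles are bounded by their $\mathrm L^2$ norm in the cell, plus that of the source. For a prepared cell $\zeta$, let $\dot\cN_\zeta\ge0$ be the $\sigma$-derivative of the form on $\partial B^1$, and write $\dot\cN_\zeta(u)=\dot\cN_\zeta(u,\bar u)$.

\subsection{Observation by the growing obstacles}

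A \emph{block} is a square $Q$ of side $r_1=\lambda^{20}$ from a fixed partition of the plane.

\begin{lemma}\label{block}
There is an event of probability at least $1-C/r_1$, determined by the skeleton in $5Q$, on which the following holds for all contents of the prepared cells. If $0\le W\le3$ and $(\cL-iW)u=g\in \mathrm L^2$ in $5Q$, then
\[
\|u\|_Q^2\le\lambda^C\Big(\sum_{\zeta\subset5Q}\dot\cN_\zeta(u)+\|g\|_{5Q}^2\Big)+r_1^{-1}\|u\|_{5Q}^2 .
\]
\end{lemma}

\begin{proof}
Consider one prepared cell. By \eqref{hadamard} and (F1) we control $u$ on $\sD\setminus\frac34\sD$. The Dirichlet problem in $\sD$ is uniformly solvable, by our choice of radii and (F4). Hence
\begin{equation}\label{cell}
\|u\|_{H^1(\frac34\sD)}\le\delta^{-C}\big(\dot\cN_\zeta(u)^{1/2}+\|g\|_\zeta\big)+\delta\|u\|_\zeta .
\end{equation}
Cut $u$ off inside every $\frac34\sD$, so that the result $\tilde u$ vanishes on every $\frac12\sD$. Then $(-\Delta-E-iW)\tilde u=\tilde g$ in the vacant set of the skeleton, and \eqref{cell} controls $\tilde g$ and $u-\tilde u$. It suffices to prove
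\begin{equation}\label{skel}
\|\tilde u\|_Q\le\lambda^C\|\tilde g\|_{4Q}+r_1^{-1}\|\tilde u\|_{4Q},
\end{equation}
and then to take for $\delta$ in \eqref{cell} a large negative power of $\lambda$. We impose two conditions on the skeleton.

The first is that $\|u'\|\le r_1^5\|(\Delta+E)u'\|$ for all $u'$ in the Dirichlet domain that are supported in $3Q$ and vanish on every $\frac12\sD$. Such functions lie in the domain of $H_{4Q}$. By Lemma~\ref{wegner}, this condition fails with probability at most $C/r_1$.

For the second, note that with positive probability a cell is prepared, has empty $B^3$, and has its circle $\partial\sD$ joined to infinity in $\Omega_X$. To see this, resample a cell whose disc $\sD$ meets the unbounded component. Call $z\in r_0\Z^2$ good if the skeleton leaves vacant a circuit in $\Lambda_{3r_0}(z)\setminus\Lambda_{2r_0}(z)$ and a path from it to the center of a prepared cell inside, both at distance $\delta_1$ from the obstacles. By (F2) and ergodicity, this has probability close to $1$ for large $r_0$ and small $\delta_1$, uniformly in $n$. We require a circuit of good sites between $Q$ and $2Q$. By (F3) this fails with probability at most $e^{-cr_1}$.

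There is then a cutoff $\theta$, equal to $1$ on $Q$ and supported in $3Q$, that varies only within $\delta_1/4$ of these vacant circuits. Apply (F1), starting from the discs on which $\tilde u=0$. It gives $\|[\Delta,\theta]\tilde u\|\le\delta^{-C}\|\tilde g\|_{4Q}+\delta\|\tilde u\|_{4Q}$. The first condition and (F4) give $\|\theta\tilde u\|\le Cr_1^{10}(\|\tilde g\|_{4Q}+\|[\Delta,\theta]\tilde u\|)$. Taking $\delta=r_1^{-12}$ proves \eqref{skel}.
\end{proof}

A \emph{tile} is a square $\cT$ of side $\lambda^{29}$ from a fixed partition, and $\cT^+=3\cT$. A tile is \emph{regular} if $4\cT$ lies in the box and Lemma~\ref{block} applies to all blocks in $\cT^+$. Regularity depends only on the skeleton. Away from the boundary it fails with probability $O(\lambda^{-2})$.

Fix a regular tile. For $1\le k\le4\lambda^5$, let $Q_k\subset\cT^+$ be $\cT$ enlarged by $2k\lambda^3$ layers of blocks. Let $\gamma_k=e^{-d}$ on the blocks that are $d\le\lambda^3$ layers away from $Q_k$, and $\gamma_k=0$ further out. Thus $\chi_{Q_k}\le\gamma_k\le\chi_{Q_{k+1}}$. Put $\dot\cN_\gamma=\sum_\zeta\gamma(\zeta)\dot\cN_\zeta$. Sum Lemma~\ref{block} over the blocks and absorb the last term. For $\gamma=\gamma_k$ or $\gamma_k^2$ we get
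\begin{equation}\label{obs}
\|\gamma^{1/2}u\|^2\le\lambda^C\big(\dot\cN_\gamma(u)+\|\gamma^{1/2}g\|^2\big)+Ce^{-\lambda^3}\|u\|^2 .
\end{equation}

For each $\zeta$ with $\gamma_k(\zeta)>0$, divide the range of $\sigma_\zeta$ into $\lceil1/\gamma_k(\zeta)\rceil$ equal intervals. A product of such intervals is a \emph{$k$-box}. Let $\E_k$ and $\P_k$ refer to the uniform law on a $k$-box, all other variables being fixed. The next lemma is a spectral shift argument, as in \cite{CHN,O}.

\begin{lemma}\label{average}
Let $\gamma=\gamma_k$. Then $\E_k\tr(\dot\cN_\gamma\im G_W)\le\lambda^C$. If $W\le2$, then $\P_k\{\|\gamma^{1/2}G_W\gamma^{1/2}\|>t\}\le\lambda^C/t$ for all $t>0$.
\end{lemma}

\begin{proof}
Rescale the $k$-box to a unit cube, of dimension at most $\lambda^C$, and consider a chord parallel to its diagonal. Along the chord, $\tr(\dot\cN_\gamma\im G_W)$ is comparable to the derivative of the argument of the perturbation determinant. The total change of this argument does not depend on the path among real perturbations, since $W>0$. The total perturbation is nonnegative, and by \eqref{sandwich} its eigenvalues satisfy $s_j\le Ce^{-j/\lambda^C}$. Add its rank one pieces one at a time. The $j$th piece changes the argument by at most $\min(\pi,Cs_j/\eta_0)$. So the integral over each chord is at most $\lambda^C$, which proves the first claim.

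For the second we may assume $t\ge\lambda^{C}$. Suppose $u=G_W\gamma^{1/2}g$ with $\|\gamma^{1/2}u\|=1$ and $\|g\|<1/t$. Then \eqref{obs} gives $\dot\cN_\gamma(u)\ge\lambda^{-C}$. On the other hand, $u=G_{W+\gamma/t}(\gamma/t)^{1/2}\xi$ with $\|\xi\|\le2t^{-1/2}$. By (F4), $\tr(\dot\cN_\gamma\im G_{W+\gamma/t})\ge t\lambda^{-C}$. Now use the first claim and Markov's inequality.
\end{proof}

\subsection{Trading an absorber for a port}

\begin{lemma}\label{trade}
Let $\cT$ be regular, $\eta_0\le W\le2$ and $0\le\eta\le1$. Let $h\in(H^1)^*$ be supported outside $\cT^+$. Averaging only over the contents of the prepared cells in $\cT^+$, we have
\[
\E\,\eta\|\chi_\cT G_{W+\eta\chi_\cT}h\|^2\le\eps^{-C_1}\,\E\sum_{b\subset\cT^+}|v_b(G_Wh)|^2+e^{-\lambda^3/3}\,\E\|G_Wh\|^2 ,
\]
with $C_1$ independent of $K$.
\end{lemma}

\begin{proof}
Changing contents or absorption in $\cT^+$ changes $\|G_Wh\|$ by a factor at most $C/\eta_0$. Normalize $h$ so that the supremum over all such changes is $1$. Put $W_0=\eta\chi_\cT$, $W_k=\gamma_k$ for $k\ge1$, and
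\[
\psi=G_Wh,\qquad\alpha_k=\|W_k^{1/2}G_{W+W_k}h\|^2\le1 .
\]
We may assume $\E\alpha_0\ge e^{-\lambda^3/2}$. Let $P_j$ be the infimum of $\|\gamma_j\psi\|^2$ over the $j$-box that contains the given configuration.

\emph{Step 1.} We claim that
\begin{equation}\label{chain}
\E\alpha_k\le\lambda^{C_2}\max_{k<j\le k+2\lambda^2}\E P_j .
\end{equation}
By symmetry, $\alpha_k^{1/2}=\scal{u,h}$, where $u=G_{W+W_k}W_k^{1/2}\xi$ and $\xi$ is a unit vector. By (F4), $\|W_k^{1/2}u\|\le1$ and $\|u\|^2\le1/\eta_0$. Hence some $j$ in the stated range satisfies $1+\|u\|_{Q_{j+1}}^2\le2(1+\|u\|_{Q_j}^2)$.

Let $\psi'$ be the value of $\psi$ at any point of the same $j$-box, and let $\delta\cN$ be the difference between the forms at the two points. On the cell $\zeta$ it has norm at most $C\gamma_j(\zeta)$. Inserting the equation of $\psi'$ for $h$, we get
\[
\alpha_k^{1/2}=\scal{\xi+iW_k^{1/2}u,W_k^{1/2}\psi'}+\delta\cN(u,\psi')\le C(1+\|u\|_{Q_{j+1}})\|\gamma_j\psi'\| .
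\]
By the choice of $j$, \eqref{obs} and (F4),
\[
\alpha_k\le C(1+\|u\|_{Q_j}^2)P_j\le\lambda^C\big(1+\tr(\dot\cN_{\gamma_j}\im G_{W+W_k})\big)P_j .
\]
Bound the right side by its sum over $j$. Since $P_j$ is constant on $j$-boxes, Lemma~\ref{average} gives \eqref{chain}.

Starting from $k=0$, pass to the maximizing $j$. Stop if $\E\alpha_j\le2\lambda^{C_2}\E P_j$. Otherwise $\E\alpha_j>2\E\alpha_k$, and we repeat. After fewer than $\lambda^3$ steps we find $j$ such that, with $P=P_j$ and $\gamma=\gamma_j$,
\begin{equation}\label{goodj}
\E\alpha_0+\E\alpha_j\le\lambda^C\,\E P .
\end{equation}

\emph{Step 2.} For a prepared cell $\zeta$ and a resonator $\beta$ of level $n$, define $G^{\zeta\beta}$ from $G_W$ by putting $\beta$ into $\zeta$ and collapsing the test triple of $\zeta$ to the center of $B^2$. Consider the event on which:
\begin{itemize}
\item $P\ge\frac1{10}\E P$, $\ \alpha_j\le\lambda^CP$, and $\|\gamma^{1/2}G_W\gamma^{1/2}\|\le\lambda^C$;
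\item for every $\zeta\subset\cT^+$, the bound $\|\gamma^{1/2}G^{\zeta\beta}\gamma^{1/2}\|\le\lambda^C$ holds for a set of $\beta$ of probability at least $\frac12$.
\end{itemize}
For large $C$ this event carries at least half of $\E P$. This follows from \eqref{goodj}, Lemma~\ref{average} and Markov's inequality, because $P$ is constant on $j$-boxes.

On this event the resolvent identity gives $\|\gamma^{1/2}\psi\|^2\le\lambda^C\alpha_j\le\lambda^CP$. Also $\|\gamma\psi\|^2\ge P$, so \eqref{obs} provides a prepared cell $\zeta$ with $\gamma(\zeta)^2\dot\cN_\zeta(\psi)\ge\lambda^{-C}P$. Comparing the two bounds,
\[
\gamma(\zeta)\ge\lambda^{-C},\qquad\lambda^{-C}P\le\dot\cN_\zeta(\psi),\qquad\|\psi\|_\zeta^2\le\lambda^CP .
\]
Fix one of the $\beta$ above. Both $G_W$ and $G^{\zeta\beta}$ are bounded by $\lambda^C$ on the cell $\zeta$. Put $\psi_1=G^{\zeta\beta}h$. The resolvent identity, used in both directions, shows that $\|\psi_1\|_\zeta\le\lambda^C\sqrt P$, and that the traces of $\psi_1$ on the three circles have total norm at least $\lambda^{-C}\sqrt P$.

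Let $v$ be the functional of $\beta$, and put $\varphi=G^{\zeta\beta}v$. Then $\|\varphi\|_\zeta\le\lambda^C$, and the Cauchy data of $\varphi$ on $\partial B^3$ have norm at least $c\|v\|\ge\eps^C$.

By (F1), $\partial_n\varphi$ and $P^{-1/2}\partial_n\psi_1$ have norm at least $\eps^C$ on the unit circle that bounds the collapsed triple. Both extend analytically to a fixed complex neighborhood of this circle, with the bound $\lambda^C$. By subharmonicity, the logarithm of each modulus has integral at least $-C\lambda$. So the product $F=\partial_n\varphi\,\partial_n\psi_1$ satisfies $|F(n_0)|\ge\eps^C\sqrt P$ at some point $n_0$ of the circle. Its derivative is at most $\lambda^C\sqrt P$.

\emph{Step 3.} Let the test triple $Y$ lie within distance $t$ of the center. Its obstacle has radial function $1+h_Y+O(t^2)$, with Lipschitz constant $O(t)$, where $h_Y(n)=\max_{y\in Y}y\cdot n$. Pull back to the unit circle and use \eqref{hadamard}. The amplitude $v(G_Wh)$ at the new port is
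\[
\mathcal A(Y)=v(\psi_1)-\int h_YF+O(\lambda^Ct^2\sqrt P).
\]
Compare $Y_1=\{tn_0^\perp,-tn_0^\perp,0\}$ with $Y_2=\{tn_0^\perp,-tn_0^\perp,t\delta n_0\}$. The function $h_{Y_2}-h_{Y_1}\ge0$ is supported within $\delta$ of $n_0$, and its integral is comparable to $t\delta^2$. Take first $\delta$, and then $t$, equal to large powers of $\eps$. Then $|\mathcal A(Y_2)-\mathcal A(Y_1)|\ge\eps^C\sqrt P$. So $|\mathcal A|\ge\eps^{C}\sqrt P$ on an $\eps^{C}$-neighborhood of $Y_1$ or of $Y_2$.

Thus, on the event of Step~2, resampling the discs $B^2$ and $B^3$ of a suitable cell $\zeta$ produces, with probability at least $\eps^C$, a port with $|v_\zeta(G_Wh)|^2\ge\eps^CP$. Resampling a fixed cell preserves the law. Summing over $\zeta$ gives $\E\sum_b|v_b(G_Wh)|^2\ge\eps^C\E P$, and \eqref{goodj} concludes the proof.
\end{proof}

\subsection{Sparse absorbers}

Let $q=\eps^{C_1+3}$. Select each regular tile independently with probability $q$, and let $A$ be the union of the selected tiles. The counting in the next proof is related to the uniform sampling of leverage scores in \cite{CLM}.

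\begin{lemma}\label{sample}
Let $r=q^{-3}$ and $W=\eta_0+\chi_A$, and consider squares centered at a point of $\Lambda_{5\ell}$. With probability tending to $1$ as $\eps\to0$, all solutions of $(\cL-iW)\psi=0$ in $\Lambda_{10r}$ satisfy
\begin{equation}\label{seen}
\|\psi\|_{\Lambda_{2r}}\le r^C\|W^{1/2}\psi\|_{\Lambda_{10r}} .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{tempered}, we may assume that the system in $\Lambda_{10r}$, without $W$, has $\|G\|\le r^C$. Then its Hilbert--Schmidt norm on $\mathrm L^2$ is also at most $r^C$. Let $\mathcal V$ be the space of solutions of $\cL u=0$ in $\Lambda_{9r}$, with the form $\mathfrak q_0(u)=\|u\|_{\Lambda_{9r}}^2$.

By Caccioppoli's inequality, restricting solutions from a square inside $\cT^+$ to a square smaller by one layer of cells is within $\frac12$ of an operator of rank $\lambda^C$. Iterating $3\lambda^3$ times, the restriction $\mathcal V\to H^1(\cT)$ is within $t_0=e^{-\lambda^3}$ of an operator of rank $\lambda^C$.

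Suppose we have a form $\mathfrak q_i\ge\mathfrak q_0$, a number $t_i\ge t_0$, and a circuit of tiles such that all but $m_i$ of its tiles satisfy
\begin{equation}\label{observed}
\|u\|_\cT^2\le t_i^2\,\mathfrak q_i(u)\quad\text{for all }u\in\mathcal V .
\end{equation}
For $i=0$ take the circuit along $\partial\Lambda_{8r}$ and $m_0=r$. Inside the circuit $u=G[-\Delta,\theta]u$, with $\theta$ varying only on the circuit. So restriction to the inside, on $(\mathcal V,\mathfrak q_i)$, is the sum of an operator of rank $m_i\lambda^C$ and one of Hilbert--Schmidt norm at most $t_{i+1}:=r^Ct_i$. For a set $A'$ of tiles inside the circuit, put
\[
\mathfrak q_{A'}(u)=\mathfrak q_i(u)+t_{i+1}^{-2}\|u\|_{A'}^2 .
\]
It follows that $0\le\log\det(\mathfrak q_{A'}/\mathfrak q_i)\le(m_i+1)\lambda^C$.

Call a tile \emph{missed} if \eqref{observed} fails for $t_{i+1}$ and $\mathfrak q_{A'}$. Adding a missed tile to $A'$ increases the logarithm of the determinant by at least $\log2$. The set of missed tiles decreases as $A'$ grows. Select the regular tiles with probability $q'$, differentiate the mean of the logarithm in $q'$, and integrate over $[0,q/2]$. At $q'=q/2$ the mean number of missed regular tiles is at most $(m_i+1)\lambda^C/q$.

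By (F3), the next annulus of width $r$ contains $r\lambda^{-C}$ disjoint circuits of regular tiles. So with high probability one of them satisfies our hypothesis, with $\mathfrak q_{i+1}=\mathfrak q_{A'}$ and $m_{i+1}\le(m_i+1)\lambda^Cr^{-2/3}$.

Two independent rounds, both contained in $A$, give $m_2=0$. Hence
\[
\|u\|_{\Lambda_{2r}}\le r^Ct_2\,\mathfrak q_2(u)^{1/2}\le r^C\big(\|u\|_{A\cap\Lambda_{9r}}+t_0\|u\|_{\Lambda_{9r}}\big).
\]
Apply this to $u=\psi-iG\chi_{\Lambda_{9r}}W\psi$ and use $t_0\le\eta_0^{1/2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{screen}}

Write $G_\eta$ for $G_W$ with $W=\eta_0+\eta\chi_A$. Let $\cY u=(\eta_0^{1/2}u,(v_b(u))_b)$, and let $\cY_D$ be the part of $\cY$ located in $D$. Define
\[
\beta(R)=\sup\big(\E\|\cY_{D'}G_\eta\cY_D^\top\|_2^2\big)^{1/2}.
\]
The supremum is over $\eta\in[0,1]$, $D=\Lambda_\rho$ and $D'=\Lambda_{\rho+2R}^c$, with $2\ell\le\rho$ and $\rho+2R\le4\ell$. Clearly $\beta\le\ell^C$.

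First take $\eta=1$. Let $\psi=G_1h$ with $h$ supported in $D$. By Lemma~\ref{sample} and (F3), outside an event of probability $\ell^2e^{-cR/r}$ there are $cR/r$ nested circuits between $D$ and $D'$, made of squares of side $r$ that satisfy \eqref{seen}. We may take them $30r$ apart. Let $\theta_j$ increase outwards from $0$ to $1$ on the $j$th circuit, and put
\[
a_j=\int\theta_jW|\psi|^2+\sum_b\theta_j(x_b)|v_b(\psi)|^2 .
\]
Testing the equation with $\theta_j\bar\psi$ gives $a_j\le\int|\nabla\theta_j||\psi||\nabla\psi|\le r^C(a_{j-1}-a_{j+1})$. So $a_{j+1}\le(1-r^{-C})a_{j-1}$. Hence there is $R_0=r^{C}$ such that the contribution of $\eta=1$ to $\beta(R)$ is at most $e^{-\lambda^3}$ for $R\ge R_0$.

Now let $D,D'$ be at distance $3R$, with $R\ge R_0$. We have $\partial_\eta G_\eta=iG_\eta\chi_AG_\eta$. Let $A_1$ consist of the tiles of $A$ that are nearer to $D'$, and $A_2$ of the others. Since $\|\cY G_\eta\eta^{1/2}\chi_A\|\le1$ by (F4),
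\[
\|\eta\,\partial_\eta\cY_{D'}G_\eta\cY_D^\top\|_2\le\|\eta^{1/2}\chi_{A_1}G_\eta\cY_D^\top\|_2+\|\eta^{1/2}\chi_{A_2}G_\eta\cY_{D'}^\top\|_2 .
\]
Expand the square of each term over tiles and over an orthonormal basis of sources. Condition on the tile being selected, and apply Lemma~\ref{trade}. The right side of that lemma refers to the system in which the tile is not selected, and its ports are at distance at least $R$ from the sources. So each term has second moment at most
\[
\tfrac{9q}{1-q}\,\eps^{-C_1}\beta(R)^2+e^{-\lambda^3/4}.
\]
Integrate against $d\eta/\eta$ over $[e^{-\lambda^3},1]$. Smaller values of $\eta$ contribute at most $e^{-\lambda^3}\eta_0^{-4}$. We obtain
\[
\beta(3R)\le\eps\,\beta(R)+e^{-\lambda^3/10}.
\]
After $\lceil4\lambda\rceil$ steps, $R$ is still at most $\eps^{-C_0}$ for a fixed $C_0$, and $\beta(\ell)\le e^{-3\lambda^2}$. With $\eta=0$ this gives $\E\|\chi_{\Lambda_{2\ell}}(\cL-i\eta_0)^{-1}\chi_{\Lambda_{4\ell}^c}\|^2\le e^{-4\lambda^2}$. Finally, $(\cL-i\eta_0)^{-1}-G$ is negligible by Lemma~\ref{tempered}. \qed

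\begin{corollary}\label{local}
Consider a system, and let $\Gamma$ be the boundary of a square. Suppose that the $10\ell$-neighborhood $\Gamma^+$ of $\Gamma$ lies in the box and contains no closed port. Let $h$ be a unit source on one side of $\Gamma$, outside $\Gamma^+$. Then, uniformly in $h$, $Gh$ is negligible near $\Gamma$ and on the other side. If a second system agrees with the first on $\Gamma^+$ and on the side of $h$, the two solutions differ negligibly.
\end{corollary}

\begin{proof}
Cut off $Gh$ in $\Lambda_{10\ell}(x)$ for $x\in\Gamma$ and apply Proposition~\ref{screen}. This shows that $Gh$ is negligible within $\ell/2$ of $\Gamma$. Let $\theta$ be a cutoff along $\Gamma$ that equals $1$ on the side of $h$. Then $\theta Gh$ solves the equation of either system up to a negligible error. Now use Lemma~\ref{tempered}.
\end{proof}

\section{Vanishing of the conductivity}\label{secD}

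Take the system of stage $n$ in $\Lambda_{100\ell}$ with all ports open. Let $0$ denote the central cell and $\mathsf a$ its area. Define the nonnegative $2\times2$ matrix
\[
\mathbf D_n=\frac1{2\mathsf a}\,\E\sum_b|S_{0b}|^2\,x_bx_b^\top ,
\]
where the sum is zero if $0$ is not a port.

Consider a larger box with all ports open. By Corollary~\ref{local}, each row of $S$ away from the boundary is negligible beyond distance $30\ell$. It also agrees, up to a negligible error, with the row computed in the surrounding box of side $100\ell$. Fix $\phi\in C_c^\infty(\R^2)$, and let $\rho\ge\ell^4$ be such that $\phi(\cdot/\rho)$ is supported well inside the box. Taylor expansion gives
\begin{equation}\label{homog}
\E\,\cQ(\phi(\cdot/\rho))=\int\nabla\phi\cdot\mathbf D_n\nabla\phi+O(\ell^3/\rho)+O(\eps).
\end{equation}

\begin{proposition}\label{vanish}
If $K$ is large, then $\mathbf D_n\to0$ as $n\to\infty$.
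\end{proposition}

\begin{proof}
\emph{Step 1: the total drop is small.} Let $L=\ell_{n+1}^4$, where $\ell_{n+1}=\eps_{n+1}^{-C_0}$. Let $f=L\phi(\cdot/L)$, where $\phi$ is supported in $\Lambda_{1/2}$ and equals $x_1$ on $\Lambda_{1/4}$. Put $d_n=\int\nabla\phi\cdot\mathbf D_n\nabla\phi$. In $\Lambda_L$, close all ports of level $n$. By Lemma~\ref{tempered} we obtain the open system of stage $n+1$, up to a negligible error.

Lemma~\ref{closing}(a) and \eqref{homog} give $d_{n+1}\le d_n+O(\eps_n)$. Hence $d_n$ converges, and the closing lowers $\E\cQ(f)$ by $o(L^2)$. The same holds with $x_2$ in place of $x_1$, so $\mathbf D_n$ is bounded. We now show that $(\mathbf D_n)_{11}\to0$; the other diagonal entry is treated in the same way.

\emph{Step 2: the function $f$ is nearly harmonic.} Fix a large $M$ and let $r=\ell^4$. Pack $\Lambda_{L/4}$ with squares of side $2M^2r$, centered at points $x_k$. Around each $x_k$ put
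\[
I=\Lambda_r,\qquad J=\Lambda_{2Mr}\setminus\Lambda_{Mr},\qquad O=\Lambda_{M^2r}^c .
\]
Call $k$ \emph{clean} if its square contains no port of level greater than $n$. This fails with probability $O(M^4r^2\eps_{n+1})=o(1)$. For every $k$, close the ports of level $n$ between $I$ and $O$. Let $g_k=(f-f(x_k))\chi_I$ if $k$ is clean, and $g_k=0$ otherwise.

For clean $k$, the function $g_k$ agrees on the open ports with a smooth cutoff of $f-f(x_k)$ at scale $r$. So Lemma~\ref{closing}(a) and \eqref{homog} give $\E\cQ(g_k)\le Cr^2$. Let $\cQ(\cdot,\cdot)$ be the bilinear form of $\cQ$, and for $t>0$ put
\[
\tilde f=f-t\sum_k\operatorname{sgn}\cQ(f,g_k)\;g_k .
\]
The $g_k$ have disjoint supports, so
\[
\cQ(\tilde f)\le\cQ(f)-2t\sum_k|\cQ(f,g_k)|+2t^2\sum_k\cQ(g_k).
\]
The function $\tilde f$ does not depend on the $w_b$ of the ports that are still open. After the remaining ports of level $n$ are closed, it coincides with $f$. Lemma~\ref{closing}(a) and Step~1 therefore give
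\[
2t\sum_k\E|\cQ(f,g_k)|\le Ct^2r^2\,\#\{k\}+o(L^2).
\]
Since $t$ is arbitrary, there is $k=k(n)$ such that, with $M$ fixed,
\begin{equation}\label{harm}
\E|\cQ(f,g_k)|=o(r^2).
\end{equation}

\emph{Step 3: an analytic test.} Fix this $k$, assume that it is clean, and subtract a constant from $f$ so that $f(x_k)=0$. Reopen the ports in $J$, and let $S$ be the resulting scattering matrix. Let $S(z)$ be the function \eqref{Sz} that describes closing them again. It acts on the ports in $I\cup O$. With $F_I=\operatorname{diag}g_k$, put
\[
\Phi(z)=\det S(z)\;\tr\big(F_I(F-S(z)^{-1}FS(z))\big).
\]
By Cramer's rule, $\Phi$ is bounded and analytic in the unit disc. On the circle $S(z)$ is unitary, and $|\Phi(z)|$ has the law of $|\cQ(f,g_k)|$. By \eqref{harm} and the mean value inequality,
\begin{equation}\label{center}
\E\big(|\Phi(0)|;\ k\text{ clean}\big)=o(r^2).
\end{equation}

We now bound $\Phi(0)$ from below. Let
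\[
\kappa=\tr(1-S(0)^*S(0))=\|S_{JI}\|_2^2+\|S_{JO}\|_2^2\le\cQ(\chi_I)+\cQ(\chi_O).
\]
There are no open ports between $I$ and $J$, or between $J$ and $O$. So we may replace $\chi_I$ and $\chi_O$ by smooth logarithmic profiles with Dirichlet integral at most $C/\log M$. This is where the small capacity of planar annuli enters. By Lemma~\ref{closing}(a) and \eqref{homog}, with probability at least $\frac12$ the square is clean and $\kappa\le C/\log M\le\frac12$.

In that case $|\det S(0)|^2\ge1-\kappa$ and $\|S(0)^{-1}\|\le2$. By Corollary~\ref{local}, applied inside $J$, the block $S_{IO}$ is negligible. Moreover, $S_{II}^{-1}-S_{II}^*=(1-S_{II}^*S_{II})S_{II}^{-1}$ has trace norm at most $2\kappa+o(1)$. Therefore
\begin{align*}
2|\Phi(0)|&\ge\tr(F_I^2-F_IS_{II}^*F_IS_{II})-2\kappa r^2-o(r^2)\\
&\ge\tfrac12\sum_{a,b\in I}|S_{ab}|^2(f_a-f_b)^2-2\kappa r^2-o(r^2).
\end{align*}
Keep only the rows $a\in\Lambda_{r/2}(x_k)$, and replace them by the rows computed in boxes of side $100\ell$. Their contributions are at most $C\ell^2$ each, with range of dependence $C\ell$. So their sum has variance $O(r^2\ell^6)=o(r^4)$, and mean $\frac14r^2((\mathbf D_n)_{11}+o(1))$. Comparing with \eqref{center}, we get $\limsup_n(\mathbf D_n)_{11}\le C/\log M$. Let $M\to\infty$.
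\end{proof}

\section{Proof of the theorems}\label{secend}

\begin{proof}[Proof of Theorem~\ref{init}]
Work at stage $n$ in $\Lambda_L$, where $L=L_n\in6\mathbb N$ is close to $\ell^6$. For disjoint regions $D,D'$, let
\[
\mathsf t(D,D')=\E\|S_{DD'}\|_2^{1/2},
\]
computed with the ports in $D\cup D'$ open and all the others closed, whatever their level. By Lemma~\ref{closing}(a) with $f=\chi_D$ and Jensen's inequality, $\mathsf t$ increases with $D$ and with $D'$. By Lemma~\ref{closing}(b), opening further ports does not increase $\E\|S_{DD'}\|_2^{1/2}$. In particular $\mathsf t$ is subadditive in $D$. Put
\[
\mathsf t(\rho)=\max\big\{\mathsf t(\Lambda_\rho(x),\Lambda_{2\rho}(x)^c):\ \Lambda_{2\rho}(x)\subset\Lambda_{L/2}\big\}.
\]
By Lemma~\ref{closing}(a), \eqref{homog} and Proposition~\ref{vanish}, $\mathsf t(\ell^4)\to0$ as $n\to\infty$.

Let $\ell^4\le\rho\le\ell^5$. Around $x$, take $D=\Lambda_{10\rho}$, $J=\Lambda_{16\rho}\setminus\Lambda_{14\rho}$ and $D'=\Lambda_{20\rho}^c$. With the ports in $D\cup J\cup D'$ open, Lemma~\ref{closing}(b) gives
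\[
\mathsf t(D,D')\le\E\|S_{DD'}\|_2^{1/2}+C\,\E\big(\|S_{DJ}\|_2^{1/2}\|S_{JD'}\|_2^{1/2}\big).
\]
By Corollary~\ref{local}, $S_{DD'}$ is negligible. By the same corollary, resampling everything outside $\Lambda_{15\rho}$ changes $\|S_{DJ}\|_2$ negligibly, and resampling everything inside changes $\|S_{JD'}\|_2$ negligibly. So the last expectation factorizes up to $O(\eps^N)$. Covering $D$ and $J$ by boundedly many squares of side $\rho$, we bound each factor by $C\mathsf t(\rho)$. Thus
\[
\mathsf t(10\rho)\le C\,\mathsf t(\rho)^2+O(\eps^N).
\]
For large $n$, after $O(\log|\log\eps|)$ steps we reach a scale $\rho\le\ell^5$ with $\mathsf t(\rho)=O(\eps^N)$.

Let $x\in\Lambda_{2L/5}$, and let the ports in $D=\Lambda_\rho(x)$ and $D'=\Lambda_{2\rho}(x)^c$ be open. We have shown that $S_{DD'}$ is negligible. Let $G^{\rm cl}$ be the inverse with all ports closed, and put $\Theta=\operatorname{diag}(i-w_b)$. Then
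\[
G^{\rm cl}=G-GV\,\Xi\,V^\top G,\qquad\Xi=(\Theta^{-1}+V^\top GV)^{-1}=\Theta-\Theta V^\top G^{\rm cl}V\Theta .
\]
The matrix $\Xi$ is tempered, and its inverse is block diagonal for $D,D'$ up to a negligible error. Hence $\Xi_{D'D}$ is negligible. By Corollary~\ref{local}, $G$ is negligible from $\Lambda_{\rho/2}(x)$ to $D'$, and from $\Lambda_{3\rho}(x)^c$ to $D$. So $G^{\rm cl}$ is negligible from $\Lambda_{\rho/2}(x)$ to $\Lambda_{3\rho}(x)^c$.

By Lemma~\ref{tempered}, the same holds for the true resolvent outside the discs $B^j$. A cutoff along cell boundaries and Lemma~\ref{wegner} remove this restriction. Summing over $x$, the norm in \eqref{suit} is negligible. Choose $N>6C_0\theta$, and then $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $\vrho=\vrho_c$, all components of $\Omega_X$ are bounded, so $H_X$ has a basis of compactly supported eigenfunctions.

Let $\vrho\ne\vrho_c$. We use the bootstrap multiscale analysis of Germinet and Klein \cite{GK1}; see also \cite{Kl}. It concerns a $\Z^2$-ergodic operator that satisfies, on an open energy interval, the hypotheses called SLI, EDI, IAD, NE and SGEE there, together with a Wegner bound $C\delta L^{2b}$. Suppose \eqref{suit} holds at an energy $E$ of this interval for some $\theta>2b$. Then, in a neighborhood of $E$, the spectrum is almost surely pure point with exponentially decaying eigenfunctions. Moreover, the bound \eqref{dyn} holds for every $s<1$, with the supremum taken over all Borel functions of the operator that are bounded by $1$ and supported in that neighborhood.

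Fix $E_1>E_0$ and take the interval $]-1,E_1[$. To work on all of $\mathrm L^2(\R^2)$ or $\mathrm L^2(\Lambda_L)$, add as a direct summand $-\Delta+E_1+1$, with Dirichlet condition, on the complementary open set. This adds no spectrum in the interval. We check the hypotheses.
\begin{itemize}
\item The geometric resolvent inequalities SLI and EDI follow from Caccioppoli's inequality, which holds for the Dirichlet problem in any open set.
\item Independence at a distance, IAD, is clear.
\item The eigenvalue count NE follows by comparison with the free Laplacian. So does the trace bound in SGEE, whose core condition follows from the Combes--Thomas estimate.
\item Since $H_{\Lambda_L}\ge L^{-2}$, Lemma~\ref{wegner} gives the Wegner bound with $b=3$.
\end{itemize}

It remains to verify \eqref{suit} with $\theta=7$ at every $E\in[0,E_0]$. For $E>0$ and $\vrho<\vrho_c$ this is Theorem~\ref{init}. For $E>0$ and $\vrho>\vrho_c$ the norm vanishes with probability tending to $1$, by (F2). For $E=0$, with probability tending to $1$ every square of side $\log L$ in $\Lambda_L$ contains a point of $X$. Then $H_{\Lambda_L}\ge(\log L)^{-3}$ by Poincar\'e's inequality, and the Combes--Thomas estimate applies.

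Cover $[0,E_0]$ by finitely many of the resulting neighborhoods. Since $E_0$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
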